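\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,stmaryrd}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathbf M}
\newcommand{\cD}{\mathcal D}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\cur}[1]{\llbracket#1\rrbracket}
\newcommand{\cone}{\mathbin{\times\mspace{-11mu}\times}}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}

\title[The sharp epiperimetric inequality]{The sharp epiperimetric inequality for two-dimensional currents and uniqueness of tangent cones at corners}
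\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the largest area needed to fill a cycle of given length in a ball of $\R^n$, $n\ge4$. This is the optimal form of White's epiperimetric inequality, and it requires no closeness to a cone. It yields a sharp monotonicity formula for area-minimizing surfaces, with sharp bounds on their curvature and solid angle. A version for arcs shows that two-dimensional almost minimizing currents have unique tangent cones at corners, cusps and junctions of the boundary, with arbitrary multiplicities.
\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be a two-dimensional area-minimizing integral current in a ball of $\R^n$ centred at the origin. Write $T_r$ for its image under $x\mapsto x/r$ and
\[
\Theta(r)=\frac{\norm T(B_r)}{\pi r^2}
\]
for its density ratio. The monotonicity formula says that $\Theta$ is nondecreasing and that $T_r$ subconverges to a cone as $r\to0$. It gives no lower bound for the speed of $\Theta$, and such a bound is what the usual proofs of uniqueness of the cone require.

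White \cite{White} obtained one from an epiperimetric inequality, a tool introduced by Reifenberg \cite{Reifenberg}. Denote by $\Fill(Z)$ the least mass of an integral current with boundary $Z$. If a cycle $Z$ in $\partial B_1$ is close to the cross-section of a minimizing cone of density $Q$, then for some $\varepsilon>0$
\begin{equation}\label{e:white}
\Fill(Z)-\pi Q\le(1-\varepsilon)\big(\M(0\cone Z)-\pi Q\big).
\end{equation}
Rivi\`ere \cite{Riviere} proved a companion inequality which governs the behaviour at infinity. De Lellis, Spadaro and Spolaor \cite{DSS} extended White's theorem to almost minimizers. Boundary points were treated by Hirsch and Marini \cite{HM} for a $C^{1,\alpha}$ curve of multiplicity one, and by De Lellis, Nardulli and Steinbr\"uchel \cite{DNS} for arbitrary multiplicity. See \cite{ESV} for two-sided inequalities at smooth cones of multiplicity one in higher dimensions.

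All these inequalities are perturbative. They hold in an unspecified neighbourhood of a cone, and say nothing about the scales at which $T$ is far from conical. The boundary results also require $\partial T$ to be carried by one regular curve, so they do not apply at a vertex of a polygon. In this paper we find the optimal form of \eqref{e:white} for arbitrary $Z$, and we prove uniqueness of tangent cones at singular points of the boundary curve. To our knowledge both questions were open.

For $\theta\ge0$ set
\[
\Phi(\theta)=\frac{\theta^2+Q(Q+1)}{2Q+1},\qquad\text{where }Q=\lfloor\theta\rfloor .
\]
For an integer $Q\ge1$ and $\kappa>0$, let $\mathbf C_{Q,\kappa}$ be the complex curve
\[
\{(z^Q,\kappa z^{Q+1}):z\in\C\}\subset\C^2\subset\R^n .
\]

\begin{theorem}\label{t:fill}
Let $Z$ be an integral $1$-cycle in $\overline B_1\subset\R^n$ with $\M(Z)=2\pi\theta$. Then
\[
\Fill(Z)\le\pi\Phi(\theta).
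\]
If $n\ge4$, equality is attained for every $\theta$. If $\theta>1$ is not an integer, equality holds only when $Z=\partial(\mathbf C_{Q,\kappa}\res B_1)$ with $Q=\lfloor\theta\rfloor$, up to an orthogonal map.
\end{theorem}

In particular \eqref{e:white} holds for every cycle in the sphere with $Q\le\theta<Q+1$, with
\[
\varepsilon=\frac{Q+1-\theta}{2Q+1}.
\]
For $n\ge4$ this value cannot be improved. The theorem leads to the following strengthening of the monotonicity formula.

\begin{theorem}\label{t:mono}
Let $T$ be area-minimizing in $B_R$, with $\partial T=0$. For every integer $Q\ge0$ and almost every $r<R$,
\begin{equation}\label{e:logistic}
r\,\Theta\,\Theta'\ge2(\Theta-Q)(Q+1-\Theta).
\end{equation}
Hence, on the interval where $Q<\Theta<Q+1$, the function
\[
W_Q(r)=\frac1{r^2}\,\frac{(\Theta(r)-Q)^Q}{(Q+1-\Theta(r))^{Q+1}}
\]
is nondecreasing. For $Q\ge1$ it is constant on $\mathbf C_{Q,\kappa}$. Conversely, if $Q\ge1$ and $W_Q(s)=W_Q(r)$ for some $s<r$, then $T=\mathbf C_{Q,\kappa}$ in $B_r$, for some $\kappa$ and up to an orthogonal map.

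If instead $\partial T$ is an integer multiple of a line through the origin, then \eqref{e:logistic} holds with $2\Theta$ in place of $\Theta$.
\end{theorem}

For $Q=0$ this recovers, for minimizers, the area bound of Brendle and Hung \cite{BH}. For $Q\ge1$ it gives explicit decay with the optimal exponents. If the density at the origin is $Q$ and $Q<\Theta(r)<Q+1$, then
\[
\Theta(s)-Q\le(W_Q(r)s^2)^{1/Q}\qquad\text{for } s<r.
\]
If $Q<\Theta(s)<Q+1$, then
\[
Q+1-\Theta(r)\le(W_Q(s)r^2)^{-1/(Q+1)}\qquad\text{for } r>s.
\]
We single out two further consequences. Neither involves the codimension or the topology of $T$.

\begin{corollary}\label{c:curv}
Let $T$ be area-minimizing in $B_R$, with $\partial T=0$ and $0\in\spt T$. If $\Theta(r)<2$ for some $r<R$, then $T$ is smooth near the origin and its second fundamental form satisfies
\[
|\mathrm{II}|^2(0)\le\frac{16}{r^2}\,\frac{\Theta(r)-1}{(2-\Theta(r))^2}.
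\]
Equality holds exactly when $T\res B_r$ is a flat disc or, up to an orthogonal map, a complex parabola $\mathbf C_{1,\kappa}\res B_r$.
\end{corollary}

Let $x^\perp$ be the component of $x$ normal to $T$. Then $|x^\perp|/|x|^3$ is the Jacobian of the radial projection of $T$ to the unit sphere. For $Q<t<Q+1$ put
\[
G(t)=\Big(1+\frac{t^2}{(t-Q)(Q+1-t)}\Big)^{1/2}.
\]

\begin{corollary}\label{c:angle}
Let $T$ be area-minimizing in $B_R$, with $\partial T=0$. If $0<s<r<R$ and $N\ge\Theta(r)$ is an integer, then
\[
\int_{B_r\setminus B_s}\frac{|x^\perp|}{|x|^3}\,d\norm T\le\pi\int_{\Theta(s)}^{\Theta(r)}G(t)\,dt\le\frac{\pi^2}2N(N+1).
\]
The first inequality is an equality for $\mathbf C_{Q,\kappa}$.
\end{corollary}

Thus the area swept by the cross-sections of $T$, over all scales together, is bounded in terms of the density alone. We now turn to the boundary.

\begin{definition}\label{d:almost}
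Let $0<\alpha\le1$. An integral $2$-current $T$ in $B_{r_0}$ is \emph{almost minimizing at $0$} if there is $C_0$ such that
\[
\norm T(B_r)\le(1+C_0r^\alpha)\norm{T+\partial X}(B_r)+C_0r^{2+\alpha}
\]
for all $r<r_0$ and all integral $3$-currents $X$ with compact support in $B_r$. We say that $\partial T$ has a \emph{$C^{1,\alpha}$ vertex at $0$} if, near the origin,
\[
\partial T=\sum_{i=1}^Nm_i\cur{\Gamma_i},
\]
where $m_i\in\Z$ and the $\Gamma_i$ are embedded $C^{1,\alpha}$ arcs issuing from $0$.
\end{definition}

The arcs may meet or be tangent to one another. The definition covers interior points, regular boundary points of any multiplicity, corners, cusps and crossings.

\begin{theorem}\label{t:unique}
Let $T$ be almost minimizing at $0$, and let $\partial T$ have a $C^{1,\alpha}$ vertex at $0$. Then $T_r$ converges as $r\to0$ to an area-minimizing cone, at a power rate in the flat norm.
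\end{theorem}

The proofs use no classification of cones and no graphical approximation. We parametrize each component of $Z$ with constant speed and fill it by its harmonic extension. For $Q=0$ this is a classical proof of the isoperimetric inequality, going back to Hurwitz \cite{Hurwitz}, and Fourier series also underlie White's competitor for graphs. What gives the sharp result is that the radius and the length of the curve control two moments of its spectrum, while the spectrum has gaps. As in \cite{HM}, we treat an arc by reflection in the boundary. Here there are two lines of reflection, and their angle shifts the spectrum. The passage from decay of the density to convergence of $T_r$ follows \cite{White,DSS}.

Section \ref{s:mono} contains the monotonicity identities. In Section \ref{s:epi} we derive the epiperimetric inequalities from an estimate for a single curve. In Section \ref{s:cones} we prove Theorem \ref{t:mono}, its corollaries and a more precise form of Theorem \ref{t:unique}. The estimate for a single curve is proved in Section \ref{s:harm}. Section \ref{s:rem} discusses the extremal curves and examples of almost minimizers.

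We use the terminology of \cite{Federer,Simon}. The oriented segment from $a$ to $b$ is $\cur{a,b}$, and $0\cone Z$ is the cone over $Z$. The nearest point projection onto a closed ball does not increase mass. So if $Z$ lies in a closed ball, $\Fill(Z)$ is attained by a current in the same ball.

\section{Monotonicity at interior and boundary points}\label{s:mono}

We first replace the boundary by its tangent cone. Let $v_i$ be the unit tangent of $\Gamma_i$ at $0$, and let $L_i=[0,\infty)v_i$.

\begin{lemma}\label{l:straight}
Let $T$ be as in Theorem \ref{t:unique}. In a smaller ball there is an integral current $\hat T$, almost minimizing at $0$ with the same $\alpha$, such that
\[
\partial\hat T=\sum_im_i\cur{L_i}\qquad\text{and}\qquad\norm{\hat T-T}(B_r)\le Cr^{2+\alpha}.
\]
\end{lemma}

\begin{proof}
Parametrize $\Gamma_i$ by arc length, so that $|\gamma_i(s)-sv_i|\le Cs^{1+\alpha}$. For small $s$ and $u\in[0,1]$, the map
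\[
F_i(s,u)=(1-u)\gamma_i(s)+usv_i
\]
satisfies $|F_i|\ge s/2$, $|\partial_sF_i|\le1$ and $|\partial_uF_i|\le Cs^{1+\alpha}$. Suitably oriented, it defines a current $G_i$ with $\partial G_i=\cur{L_i}-\cur{\Gamma_i}$ near $0$ and $\norm{G_i}(B_r)\le Cr^{2+\alpha}$. Take $\hat T=T+\sum m_iG_i$. This changes both sides of the inequality in Definition \ref{d:almost} by at most $Cr^{2+\alpha}$.
\end{proof}

For the rest of this section $\partial T=\sum m_i\cur{L_i}$, possibly zero. For almost every $r$ the slice $Z_r=\langle T,|\cdot|,r\rangle$ is integral, $\norm T(\partial B_r)=0$, and
\[
\partial(T\res B_r)=Z_r+\sum_im_i\cur{0,rv_i}=\partial(0\cone Z_r).
\]
We set
\[
\theta(r)=\frac{\M(Z_r)}{2\pi r},\qquad g=\Big(1-\frac{|x^\perp|^2}{|x|^2}\Big)^{1/2}.
\]
Thus $\M(0\cone Z_r)=\pi r^2\theta(r)$, and $g$ is the length of the tangential gradient of $|x|$.

Suppose that $T$ is almost minimizing at $0$. Let $H$ be an optimal filling of $\partial(T\res B_r)$ in $\overline B_r$. Apply Definition \ref{d:almost} to $X=0\cone(H-T\res B_r)$ in $B_{r'}$, and let $r'\downarrow r$. For almost every $r$ we obtain
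\begin{equation}\label{e:compare}
\Theta(r)\le(1+Cr^\alpha)\frac{\Fill(\partial(T\res B_r))}{\pi r^2}+Cr^\alpha .
\end{equation}
If $T$ is minimizing, this holds with $C=0$.

\begin{proposition}\label{p:almost}
If $T$ is almost minimizing at $0$, then $\Theta_0=\lim_{r\to0}\Theta(r)$ exists and is finite. For small $r$,
\begin{gather}
d\Theta\ge2(\theta-\Theta)\frac{dr}r\quad\text{as measures},\qquad\theta-\Theta\ge-Cr^\alpha\quad\text{a.e.},\label{e:dTheta}\\
\int_{B_r}\frac{|x^\perp|^2}{2|x|^4}\,d\norm T\le\pi(\Theta(r)-\Theta_0)+Cr^\alpha.\label{e:perp}
\end{gather}
\end{proposition}

\begin{proof}
Integration by parts and the coarea formula give
\begin{align*}
\int_{B_r\setminus B_s}\frac{d\norm T}{|x|^2}&=\pi(\Theta(r)-\Theta(s))+2\pi\int_s^r\Theta\,\frac{d\rho}\rho,\\
\int_{B_r\setminus B_s}\frac{g\,d\norm T}{|x|^2}&=2\pi\int_s^r\theta\,\frac{d\rho}\rho .
\end{align*}
Subtracting,
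\begin{equation}\label{e:identity}
\int_{B_r\setminus B_s}\frac{1-g}{|x|^2}\,d\norm T=\pi(\Theta(r)-\Theta(s))-2\pi\int_s^r(\theta-\Theta)\frac{d\rho}\rho .
\end{equation}
The left side is nonnegative, which proves the first inequality in \eqref{e:dTheta}.

Using the cone as a filling in \eqref{e:compare}, we get $\theta-\Theta\ge-Cr^\alpha(1+\Theta)$. Hence $e^{C'r^\alpha}(1+\Theta)$ is nondecreasing for a suitable $C'$. So $\Theta$ is bounded near $0$ and has a limit, and the second inequality in \eqref{e:dTheta} follows. Finally, $1-g\ge|x^\perp|^2/(2|x|^2)$, so \eqref{e:perp} follows by letting $s\to0$ in \eqref{e:identity}.
\end{proof}

For minimizers the first variation gives more. We use Chang's theorem \cite{Chang,DSS3}: away from $\spt\partial T$ and a discrete set, a two-dimensional minimizer is locally an integer multiple of a real analytic minimal surface.

\begin{lemma}\label{l:CS}
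If $T$ is area-minimizing in $B_R$, then $\Theta$ is locally absolutely continuous on $(0,R)$. For almost every $r$,
\begin{equation}\label{e:slices}
\int g\,d\norm{Z_r}=2\pi r\Theta,\qquad\int\frac1g\,d\norm{Z_r}=2\pi r\Theta+\pi r^2\Theta',
\end{equation}
and
\begin{equation}\label{e:CS}
\theta^2\le\Theta^2+\tfrac12r\Theta\Theta'.
\end{equation}
\end{lemma}

\begin{proof}
On the regular part $\Delta|x|^2=4$, so $g>0$ almost everywhere. The coarea formula then gives the absolute continuity and the second identity. The flow of a radial vector field $\varphi(|x|)x$ preserves $\partial T$, so the first variation of $T$ along it vanishes. Letting $\varphi$ tend to the indicator function of $[0,r)$ gives $2\norm T(B_r)=r\int g\,d\norm{Z_r}$, which is the first identity. By the Cauchy--Schwarz inequality, $\M(Z_r)^2$ is at most the product of the two integrals. This is \eqref{e:CS}.
\end{proof}

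\section{The epiperimetric inequality for arbitrary cross-sections}\label{s:epi}

The main estimate concerns a single curve. We postpone its proof to Section \ref{s:harm} and first derive its consequences.

\begin{lemma}\label{l:curve}
Let $\gamma$ be a Lipschitz curve in $\overline B_1$.
\begin{itemize}
\item[(a)] If $\gamma$ is closed and has length $2\pi\sigma$, then for every integer $Q\ge0$
\[
\Fill(\cur\gamma)\le\pi\,\frac{\sigma^2+Q(Q+1)}{2Q+1}.
\]
If $1\le Q<\sigma<Q+1$ and equality holds, then $\cur\gamma=\partial(\mathbf C_{Q,\kappa}\res B_1)$ for some $\kappa$, up to an orthogonal map.
\item[(b)] Suppose that $\gamma$ has length $\pi\sigma$ and runs from $v$ to $w$, where $v\ne w$ are unit vectors forming the angle $\pi\beta$. Let $0\le a<b$ be such that $(a,b)$ contains no point of $\Z\cup(\Z+\beta)\cup(\Z-\beta)$. Then
\[
\Fill\big(\cur\gamma+\cur{w,0}+\cur{0,v}\big)\le\frac\pi2\,\frac{\sigma^2+ab}{a+b}.
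\]
\end{itemize}
\end{lemma}

We will repeatedly use the identity
\begin{equation}\label{e:gap}
\sigma-\frac{\sigma^2+ab}{a+b}=\frac{(\sigma-a)(b-\sigma)}{a+b}.
\end{equation}
For $(a,b)=(Q,Q+1)$ the right side is positive only when $Q<\sigma<Q+1$. Therefore
\begin{equation}\label{e:min}
\Phi(\sigma)=\min_{Q\in\Z,\ Q\ge0}\frac{\sigma^2+Q(Q+1)}{2Q+1}.
\end{equation}
In particular $\Phi$ is continuous and increasing.

\begin{lemma}\label{l:super}
For $x,y>0$ we have $\Phi(x)+\Phi(y)\le\Phi(x+y)$. The inequality is strict if $x+y$ is not an integer.
\end{lemma}

\begin{proof}
Let $h$ be the $1$-periodic function equal to $x(1-x)$ on $[0,1]$. By \eqref{e:gap},
\[
x-\Phi(x)=\frac{h(x)}{2\lfloor x\rfloor+1}.
\]
For $x,y\in[0,1]$, the difference $h(x)+h(y)-h(x+y)$ equals $2xy$ if $x+y\le1$, and $2(1-x)(1-y)$ otherwise. So $h$ is subadditive, and strictly so unless one of the arguments is an integer. Since $\lfloor x\rfloor,\lfloor y\rfloor\le\lfloor x+y\rfloor$, the inequality follows.

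It remains to check strictness when, say, $y$ is a positive integer and $x$ is not an integer. In that case $h(x)=h(x+y)>0$ and $\lfloor x\rfloor<\lfloor x+y\rfloor$.
\end{proof}

By \cite[4.2.25]{Federer}, an integral $1$-current $Z$ is a finite or countable sum of oriented simple Lipschitz curves $Z_j$, with
\begin{equation}\label{e:decomp}
\M(Z)=\sum_j\M(Z_j),\qquad\M(\partial Z)=\sum_j\M(\partial Z_j).
\end{equation}
So exactly $\frac12\M(\partial Z)$ of these curves are arcs, their endpoints lie in $\spt\partial Z$, and the other curves are closed. We write $\theta_j=\M(Z_j)/2\pi$. Fillings of the pieces can be added, since their masses will be summable.

\begin{proof}[Proof of Theorem \ref{t:fill}]
All the $Z_j$ are closed. Lemmas \ref{l:curve}(a) and \ref{l:super} give
\[
\Fill(Z)\le\pi\sum_j\Phi(\theta_j)\le\pi\Phi(\theta).
\]
If $\theta$ is not an integer and there are at least two pieces, the last inequality is strict. The equality case therefore reduces to that of Lemma \ref{l:curve}(a). Remark \ref{r:models} shows that the bound is attained.
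\end{proof}

We now allow a boundary. Fix unit vectors $v_1,\dots,v_N$ and integers $m_i$ with $\sum m_i=0$, and put $K=\frac12\sum|m_i|$. Let $\mathcal B$ be the finite set consisting of $0$ and the numbers $\pm\pi^{-1}\angle(v_i,v_j)$. Define
\[
\Lambda=\Z+\mathcal B,\qquad\cD=\tfrac12\big(\Z+\underbrace{\mathcal B+\dots+\mathcal B}_{K\text{ times}}\big).
\]
Both sets are closed and discrete. Let $\delta\in(0,1]$ be the least distance between distinct points of $\Lambda$.

\begin{proposition}\label{p:epi}
Let $Z$ be an integral $1$-current in $\partial B_1$ with $\M(Z)=2\pi\theta$, such that $Y=Z+\sum m_i\cur{0,v_i}$ is a cycle. Then
\begin{equation}\label{e:epi}
\frac1\pi\Fill(Y)\le\theta-\frac{\delta}{8\theta+2}\dist(\theta,\cD).
\end{equation}
If all the $v_i$ lie on one line, then also $\Fill(Y)\le\frac\pi2\Phi(2\theta)$.
\end{proposition}

\begin{proof}
Decompose $Z$ as in \eqref{e:decomp}. There are at most $K$ arcs, and each joins two of the $v_i$. Close each arc by the two radii through its endpoints, and call the result $Y_j$. For closed pieces let $Y_j=Z_j$. Since $Y=Z-0\cone\partial Z$, we have $Y=\sum Y_j$.

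Let $Z_j$ be an arc, and put $\sigma=2\theta_j$. Choose consecutive points $0\le a<b$ of $\Lambda$ with $a\le\sigma\le b$. Then $a+b\le2\sigma+1\le4\theta+1$, and
\[
(\sigma-a)(b-\sigma)\ge\tfrac\delta2\dist(\sigma,\Lambda).
\]
Lemma \ref{l:curve}(b) and \eqref{e:gap} give
\[
\frac1\pi\Fill(Y_j)\le\theta_j-\frac\delta{8\theta+2}\dist\big(\theta_j,\tfrac12\Lambda\big).
\]
For a closed piece, Lemma \ref{l:curve}(a) gives the same bound with $\Z$ in place of $\frac12\Lambda$.

For each $j$ choose a point $d_j$ nearest to $\theta_j$, in $\frac12\Lambda$ for arcs and in $\Z$ for closed pieces. Only finitely many $d_j$ are nonzero, and $\sum d_j\in\cD$. Hence $\dist(\theta,\cD)\le\sum|\theta_j-d_j|$, and \eqref{e:epi} follows by summation.

If the $v_i$ lie on one line, then $\beta=1$ for every arc, so $\Fill(Y_j)\le\frac\pi2\Phi(2\theta_j)$. The same holds for closed pieces, because $2\Phi(\theta_j)\le\Phi(2\theta_j)$. We conclude by Lemma \ref{l:super}.
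\end{proof}

\section{Tangent cones and proofs of the main results}\label{s:cones}

We begin with minimizers.

\begin{proof}[Proof of Theorem \ref{t:mono}]
By \eqref{e:compare} and Theorem \ref{t:fill}, $\Theta\le\Phi(\theta)$ for almost every $r$. By \eqref{e:min}, this implies $\theta^2\ge(2Q+1)\Theta-Q(Q+1)$ for every $Q\ge0$. Together with \eqref{e:CS} we obtain
\[
\tfrac12r\Theta\Theta'\ge(2Q+1)\Theta-Q(Q+1)-\Theta^2=(\Theta-Q)(Q+1-\Theta),
\]
which is \eqref{e:logistic}. Where $Q<\Theta<Q+1$, it follows that
\[
(\log W_Q)'=\frac{\Theta\Theta'}{(\Theta-Q)(Q+1-\Theta)}-\frac2r\ge0 .
\]
If $\partial T$ is a multiple of a line, Proposition \ref{p:epi} gives $2\Theta\le\Phi(2\theta)$. Since \eqref{e:CS} is homogeneous in $(\theta,\Theta)$, the same computation applies to $(2\theta,2\Theta)$.

The curves $\mathbf C_{Q,\kappa}$ are treated in Remark \ref{r:models}. Suppose conversely that $\partial T=0$, $Q\ge1$ and $W_Q(s)=W_Q(r)$. For almost every $\rho\in(s,r)$, all the inequalities above are equalities. So $Q<\theta(\rho)<Q+1$, and the rescaled slice is extremal in Theorem \ref{t:fill}. After an orthogonal map, $Z_\rho=\partial(\mathbf C\res B_\rho)$ with $\mathbf C=\mathbf C_{Q,\kappa}$.

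The currents $T\res B_\rho$ and $\mathbf C\res B_\rho$ are both minimizing, so they have the same mass. Hence
\[
T'=T\res B_\rho+\mathbf C\res(\R^n\setminus B_\rho)
\]
is calibrated by the K\"ahler form of $\C^2$, and is minimizing in $\R^n$. The complement of a discrete set in $\mathbf C$ is connected. So Chang's theorem and analytic continuation show that $\spt T'$ contains all of $\mathbf C$. Equality of the masses gives $T'=\mathbf C$. Now let $\rho\uparrow r$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:curv}]
The density at the origin lies in $[1,2)$. If it exceeded $1$, then $W_1(s)$ would tend to $+\infty$ as $s\to0$, contrary to Theorem \ref{t:mono}. So it equals $1$, and Allard's theorem \cite{Allard} applies. Near the origin, $T$ is the graph over its tangent plane of a smooth function
\[
u(y)=\tfrac12\mathrm{II}(y,y)+O(|y|^3),
\]
where $\mathrm{II}$ is trace free. With $D_s$ the disc of radius $s$ in that plane,
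\begin{align*}
\norm T(B_s)&=\pi s^2+\frac12\int_{D_s}|Du|^2-\frac1{2s}\int_{\partial D_s}|u|^2+O(s^5)\\
&=\pi s^2+\frac\pi{16}|\mathrm{II}|^2(0)\,s^4+O(s^5).
\end{align*}
If $\Theta(s)=1$ for some $s>0$, then $T$ is flat in $B_s$ and the inequality is trivial. In this case equality means $\Theta(r)=1$, that is, $T\res B_r$ is a flat disc. Otherwise
\[
\tfrac1{16}|\mathrm{II}|^2(0)=\lim_{s\to0}W_1(s)\le W_1(r),
\]
and equality holds exactly when $W_1$ is constant on $(0,r]$. Theorem \ref{t:mono} then identifies $T$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:angle}]
By the coarea formula, the integral on the left equals $\int_s^rJ(\rho)\,d\rho$, where
\[
J(\rho)=\frac1{\rho^2}\int\frac{\sqrt{1-g^2}}g\,d\norm{Z_\rho}.
\]
The Cauchy--Schwarz inequality and \eqref{e:slices} give
\[
J\le\frac1{\rho^2}\Big(\int\frac{1-g^2}g\,d\norm{Z_\rho}\Big)^{1/2}\Big(\int\frac1g\,d\norm{Z_\rho}\Big)^{1/2}=\pi\Big(\Theta'\Big(\Theta'+\frac{2\Theta}\rho\Big)\Big)^{1/2}.
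\]
On the set where $\Theta$ is an integer, $\Theta'=0$ and hence $J=0$ almost everywhere. Elsewhere \eqref{e:logistic} gives $J\le\pi G(\Theta)\Theta'$. A change of variables proves the first inequality.

For $Q<t<Q+1$ we have
\[
t^2+(t-Q)(Q+1-t)=(2Q+1)t-Q(Q+1)\in[Q^2,(Q+1)^2].
\]
Since $\int_0^1(t(1-t))^{-1/2}dt=\pi$, it follows that
\begin{equation}\label{e:G}
\pi Q\le\int_Q^{Q+1}G(t)\,dt\le\pi(Q+1).
\end{equation}
Summing over $Q<N$ proves the second inequality. The equality case is checked in Remark \ref{r:models}.
\end{proof}

Theorem \ref{t:unique} is contained in the next statement. Here $\cD$ and $\delta$ are formed from the tangents $v_i$ and the multiplicities $m_i$. Note that $\sum m_i=0$, because $\partial\partial T=0$.

\begin{theorem}\label{t:precise}
Let $T$ be as in Theorem \ref{t:unique}. Then $\Theta_0=\lim_{r\to0}\Theta(r)$ exists and belongs to $\cD$. Put
\[
\tau=\min\Big\{\frac\alpha2,\ \frac\delta{8\Theta_0+18}\Big\}.
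\]
There is an area-minimizing cone $S$, with $\partial S=\sum m_i\cur{L_i}$ and $\norm S(B_1)=\pi\Theta_0$, such that for small $r$
\begin{itemize}
\item[(i)] $|\Theta(r)-\Theta_0|\le Cr^\tau$;
\item[(ii)] $T_r-S=R_r+\partial X_r$ in $B_2$, with $\norm{R_r}(B_2)+\norm{X_r}(B_2)\le Cr^{\tau/2}$.
\end{itemize}
\end{theorem}

\begin{proof}
Replacing $T$ by the current of Lemma \ref{l:straight} changes $\Theta$ by $O(r^\alpha)$, and changes $T_r$ by a current of mass $O(r^\alpha)$ in $B_2$. So we may assume that $\partial T=\sum m_i\cur{L_i}$. Proposition \ref{p:almost} gives the existence of $\Theta_0$. We consider only radii so small that $\Theta\le\Theta_0+1$, and we set $c=\delta/(8\Theta_0+18)$.

\emph{Step 1: a differential inequality.} We claim that, for almost every $r$,
\begin{equation}\label{e:claim}
2(\theta-\Theta)\ge c\dist(\Theta,\cD)-Cr^\alpha .
\end{equation}
This is clear if $\theta>\Theta+1$, since $\dist(\cdot,\cD)\le1$. Otherwise $\theta\le\Theta_0+2$, and \eqref{e:compare} and \eqref{e:epi} give
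\[
c\dist(\theta,\cD)\le\theta-\Theta+Cr^\alpha .
\]
By \eqref{e:dTheta} we also have $|\theta-\Theta|\le\theta-\Theta+Cr^\alpha$. Since $c\le1$, the claim follows from the triangle inequality.

\emph{Step 2: decay of the density.} By \eqref{e:dTheta} and \eqref{e:claim},
\[
d\Theta\ge\big(c\dist(\Theta,\cD)-Cr^\alpha\big)\frac{dr}r .
\]
If $\Theta_0\notin\cD$, the right side would have infinite integral near $0$. Hence $\Theta_0\in\cD$.

Put $e=\Theta-\Theta_0$. Since $\cD$ is discrete, $\dist(\Theta,\cD)=|e|$ for small $r$. As $c|e|\ge\tau e$, we get
\[
d(r^{-\tau}e)\ge-Cr^{\alpha-\tau-1}dr .
\]
Integrating from $r$ to a fixed radius gives $e(r)\le Cr^\tau$. The lower bound $e(r)\ge-Cr^\alpha$ follows from \eqref{e:perp}. This proves (i). Using \eqref{e:perp} again, together with the Cauchy--Schwarz inequality, we obtain
\begin{equation}\label{e:L1}
\int_{B_r}|x^\perp|\,d\norm T\le r^2\,\norm T(B_r)^{1/2}\Big(\int_{B_r}\frac{|x^\perp|^2}{|x|^4}\,d\norm T\Big)^{1/2}\le Cr^{3+\tau/2}.
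\end{equation}

\emph{Step 3: convergence.} Fix $M\ge2$, let $s<r$ be small, and put $h(\lambda,x)=x/\lambda$. In $B_M$ the homotopy formula reads
\[
T_r-T_s=\partial h_\sharp(\cur{s,r}\times T)+h_\sharp(\cur{s,r}\times\partial T).
\]
The last term is a rectifiable $2$-current supported in finitely many rays, so it vanishes. By \eqref{e:L1},
\[
\norm{h_\sharp(\cur{s,r}\times T)}(B_M)\le\int_s^r\lambda^{-4}\int_{B_{M\lambda}}|x^\perp|\,d\norm T\,d\lambda\le C_M\,r^{\tau/2}.
\]
The same estimate shows that these $3$-currents converge locally in mass as $s\to0$. Call the limit $X_r$. Then $T_s$ converges to a current $S$ with $T_r-S=\partial X_r$, which proves (ii).

The masses of $T_s$ and $\partial T_s$ are locally bounded, so $S$ is locally integral by the compactness theorem. It has the stated boundary. It is a cone, because $S_\lambda=\lim_{s\to0}T_{\lambda s}=S$ for every $\lambda>0$.

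\emph{Step 4: minimality of $S$.} Choose $t\in(1,2)$ such that \eqref{e:compare} holds at the radius $tr$, and such that the slice $P=\langle X_r,|\cdot|,t\rangle$ is integral with $\M(P)\le Cr^{\tau/2}$. Then
\[
\partial(T_r\res B_t)=\partial(S\res B_t-P).
\]
Since $S$ is a cone, \eqref{e:compare} gives
\[
\pi\Theta(tr)\le\Fill(\partial(S\res B_1))+o(1)\qquad\text{as }r\to0.
\]
Together with the lower semicontinuity of mass, this yields
\[
\norm S(B_1)\le\pi\Theta_0\le\Fill(\partial(S\res B_1))\le\norm S(B_1).
\]
So $S$ is area-minimizing and has density $\Theta_0$.
\end{proof}

\section{Harmonic extension}\label{s:harm}

In this section we prove Lemma \ref{l:curve}. We may assume that $\sigma>0$. Parametrize $\gamma$ with constant speed $\sigma$, on $[0,2\pi]$ in case (a) and on $[0,\pi]$ in case (b). In case (a) we set $(a,b)=(Q,Q+1)$.

\emph{Step 1: the spectrum.} In case (a), extend $\gamma$ periodically and put $E=\Z$.

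In case (b), let $R_v$ and $R_w$ be the orthogonal maps that fix the lines $\R v$ and $\R w$, respectively, and equal $-1$ on their orthogonal complements. The product $R=R_wR_v$ is a rotation by the angle $2\pi\beta$ in a plane containing $v$ and $w$, and is the identity on the complement of that plane. Extend $\gamma$ to $\R$ by
\begin{equation}\label{e:sym}
\gamma(-s)=R_v\gamma(s),\qquad\gamma(s+2\pi)=R\gamma(s).
\end{equation}
These rules are compatible, because $R_vRR_v=R^{-1}$. The extension is continuous, because $R_vv=v$ and $R_ww=w$. It still satisfies $|\gamma|\le1$ and $|\gamma'|=\sigma$. Put $E=\Z\cup(\Z+\beta)\cup(\Z-\beta)$.

Decompose $\C^n$ into the mutually orthogonal eigenspaces of $R$. The component of $\gamma$ for the eigenvalue $e^{2\pi i\nu}$ becomes $2\pi$-periodic after multiplication by $e^{-i\nu s}$. So in both cases
\[
\gamma(s)=\sum_{\mu\in E}c_\mu e^{i\mu s},\qquad c_{-\mu}=\overline{c_\mu},
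\]
and Parseval's identity gives
\begin{equation}\label{e:moments}
\sum|c_\mu|^2=\frac1{2\pi}\int_{-\pi}^\pi|\gamma|^2\le1,\qquad\sum\mu^2|c_\mu|^2=\sigma^2 .
\end{equation}
In particular the series converges uniformly and in $H^1_{\mathrm{loc}}$.

The set $E$ is symmetric and does not meet $(a,b)$. Therefore $(|\mu|-a)(|\mu|-b)\ge0$ for all $\mu\in E$. Multiplying by $|c_\mu|^2$ and summing, we obtain from \eqref{e:moments}
\begin{equation}\label{e:sumrule}
\sum|\mu||c_\mu|^2\le\frac{\sigma^2+ab}{a+b}.
\end{equation}

\emph{Step 2: the competitor.} In polar coordinates $(r,s)$ define the real map
\[
U(r,s)=\sum_{\mu\in E}c_\mu r^{|\mu|}e^{i\mu s}.
\]
Its domain $\Omega$ is the unit disc in case (a) and the upper half disc in case (b). By Parseval's identity,
\[
\frac12\int_0^1\!\int_{-\pi}^\pi\big(|U_r|^2+r^{-2}|U_s|^2\big)\,r\,ds\,dr=\pi\sum|\mu||c_\mu|^2 .
\]
In case (b), \eqref{e:sym} means that $c_{-\mu}=R_vc_\mu$ and $Rc_\mu=e^{2\pi i\mu}c_\mu$. So $U(r,\cdot)$ also satisfies \eqref{e:sym}. Hence the integrand above is even in $s$, and
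\begin{equation}\label{e:lines}
U(r,0)\in\R v,\qquad U(r,\pi)\in\R w .
\end{equation}
The area of a map is at most half its Dirichlet integral. So, by \eqref{e:sumrule}, the area of $U|_\Omega$ is at most the bound claimed in the lemma.

\emph{Step 3: the boundary of the competitor.} Let $U_k$ and $\gamma_k$ be the partial sums over $|\mu|\le k$. In case (b), $U_k$ satisfies \eqref{e:lines} as well. The map $U_k$ is smooth for $r>0$, has finite area, and has radial images of finite length. The curves $U_k(r,\cdot)$ tend to the point $c_0$ in $C^1$ as $r\to0$. Hence the push-forwards of $\Omega\cap\{r>\epsilon\}$ converge, as $\epsilon\to0$, to an integral current $H_k$ whose mass is at most the area of $U_k|_\Omega$.

In case (a), $\partial H_k=\cur{\gamma_k}$. In case (b), a path inside a line defines the same current as the segment between its endpoints. Therefore
\[
\partial H_k=\cur{\gamma_k}+\cur{\gamma_k(\pi),c_0}+\cur{c_0,\gamma_k(0)} .
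\]
Here $c_0\in\R v\cap\R w$, so either $c_0=0$ or the two lines coincide. In either case we may replace $c_0$ by $0$ in this formula.

Now $\gamma_k\to\gamma$ and $U_k\to U$, both uniformly and in $H^1$. So the areas converge, and the boundaries $\partial H_k$ converge with bounded mass to the cycle in the lemma. By the compactness theorem, this cycle bounds an integral current whose mass is at most the area of $U|_\Omega$. This proves both inequalities.

\emph{Step 4: equality.} Suppose that equality holds in (a), with $1\le Q<\sigma<Q+1$. Then $U$ is weakly conformal and \eqref{e:sumrule} is an equality. Hence $|\gamma|\equiv1$, and only the frequencies $\pm Q$ and $\pm(Q+1)$ occur. Thus
\[
U=2\operatorname{Re}(pz^Q+qz^{Q+1}),\qquad p,q\in\C^n,
\]
where $p,q\ne0$ because $\sigma$ is not an integer. Write $\cdot$ for the complex bilinear product. Conformality means $U_z\cdot U_z=0$, that is,
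\[
p\cdot p=p\cdot q=q\cdot q=0 .
\]
It follows that
\[
1=|\gamma(s)|^2=2|p|^2+2|q|^2+4\operatorname{Re}(\bar p\cdot q\,e^{is}),
\]
and so $\bar p\cdot q=0$. The vectors $\operatorname{Re}p,\operatorname{Im}p,\operatorname{Re}q,\operatorname{Im}q$ are therefore mutually orthogonal, with $|\operatorname{Re}p|=|\operatorname{Im}p|$ and $|\operatorname{Re}q|=|\operatorname{Im}q|$. In suitable orthonormal coordinates,
\[
U(z)=(\lambda z^Q,\lambda'z^{Q+1}),\qquad\lambda,\lambda'>0,\qquad\lambda^2+\lambda'^2=1 .
\]
This map parametrizes $\mathbf C_{Q,\kappa}\cap B_1$ with $\kappa=\lambda'\lambda^{-(Q+1)/Q}$.\qed

\section{Remarks on the extremal curves and on almost minimality}\label{s:rem}

\begin{remark}[The extremal curves]\label{r:models}
The curve $\mathbf C_{Q,\kappa}$ is area-minimizing by Wirtinger's inequality. Put $u=\kappa^2|z|^2$. The circle of radius $|z|$ is mapped into the sphere of radius $r$, where $r^2=|z|^{2Q}(1+u)$. A direct computation gives
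\[
\Theta(r)=\frac{Q+(Q+1)u}{1+u},\qquad\theta(r)^2=\frac{Q^2+(Q+1)^2u}{1+u}.
\]
Hence $\Theta=\Phi(\theta)$, and $\theta$ takes every value in $(Q,Q+1)$. The remaining values of $\theta$ are realized by multiples of a great circle and, for $\theta<1$, by round circles of radius $\theta$. So Theorem \ref{t:fill} is sharp for $n\ge4$.

Moreover
\[
W_Q=\frac{u^Q(1+u)}{r^2}=\kappa^{2Q},
\]
so \eqref{e:logistic} is an equality. By symmetry $g$ is constant on each slice. Thus every step in the proof of the first inequality of Corollary \ref{c:angle} is an equality too.
\end{remark}

\begin{remark}[The quadratic bound]
The order $N^2$ in Corollary \ref{c:angle} is optimal among bounds independent of $n$. Consider the complex curve
\[
z\mapsto\big(\epsilon^{k(k-1)/2}z^k\big)_{k=1}^N\in\C^N,
\]
whose density at infinity is $N$. Let $1\le Q<N$. Where $|z|$ is comparable to $\epsilon^{-Q}$, the components with $k=Q$ and $k=Q+1$ dominate the others by a factor of order $1/\epsilon$. After rescaling, this part of the curve converges smoothly on compact annuli to a copy of $\mathbf C_{Q,1}$ as $\epsilon\to0$. These parts are disjoint for different $Q$. So the total solid angle tends to $\pi\int_1^NG$, which by \eqref{e:G} is at least $\frac{\pi^2}2N(N-1)$.
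\end{remark}

\begin{remark}[Limitations]
The extremal curves span four dimensions. In $\R^3$ the inequality of Theorem \ref{t:fill} is therefore strict for every non-integer $\theta>1$, and we do not determine the optimal function there. We do not claim that the boundary version of \eqref{e:logistic}, or the exponent $\tau$, is optimal. Stationarity alone does not imply \eqref{e:logistic}: three half-planes meeting at equal angles have $\Theta\equiv3/2$.
\end{remark}

\begin{remark}[Almost minimizers]
The following two classes satisfy the inequality of Definition \ref{d:almost}, whatever their boundary; compare \cite{DSS,HM}.

First, let $T$ minimize area for a $C^{0,\alpha}$ Riemannian metric, and choose linear coordinates in which the metric is Euclidean at $0$. Riemannian and Euclidean masses in $B_r$ then differ by a factor $1+O(r^\alpha)$, which gives the inequality.

Second, let $T$ be semicalibrated by a $C^{0,\alpha}$ form $\omega$. This means that $\omega$ has comass at most one and $\omega(\vec T)=1$ almost everywhere. The constant form $\omega(0)$ is closed, so
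\[
(1-Cr^\alpha)\norm T(B_r)\le(T\res B_r)(\omega(0))\le\norm{T+\partial X}(B_r).
\]

In both cases, if the boundary is a finite sum of $C^{1,\alpha}$ arcs with integer multiplicities, Theorem \ref{t:unique} gives a unique tangent cone at every point.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Allard} W.~K. Allard, On the first variation of a varifold, \emph{Ann. of Math. (2)} 95 (1972), 417--491.

\bibitem{BH} S. Brendle and P.-K. Hung, Area bounds for minimal surfaces that pass through a prescribed point in a ball, \emph{Geom. Funct. Anal.} 27 (2017), 235--239.

\bibitem{Chang} S.~X. Chang, Two-dimensional area minimizing integral currents are classical minimal surfaces, \emph{J. Amer. Math. Soc.} 1 (1988), 699--778.

\bibitem{DNS} C. De Lellis, S. Nardulli and S. Steinbr\"uchel, Uniqueness of boundary tangent cones for $2$-dimensional area-minimizing currents, arXiv:2111.02981.

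\bibitem{DSS} C. De Lellis, E. Spadaro and L. Spolaor, Uniqueness of tangent cones for two-dimensional almost-minimizing currents, \emph{Comm. Pure Appl. Math.} 70 (2017), 1402--1421.

\bibitem{DSS3} C. De Lellis, E. Spadaro and L. Spolaor, Regularity theory for $2$-dimensional almost minimal currents III: Blowup, \emph{J. Differential Geom.} 116 (2020), 125--185.

\bibitem{ESV} N. Edelen, L. Spolaor and B. Velichkov, The symmetric (log-)epiperimetric inequality and a decay-growth estimate, arXiv:2304.11129.

\bibitem{Federer} H. Federer, \emph{Geometric Measure Theory}, Springer, New York, 1969.

\bibitem{HM} J. Hirsch and M. Marini, Uniqueness of tangent cones to boundary points of two-dimensional almost-minimizing currents, arXiv:1909.13383.

\bibitem{Hurwitz} A. Hurwitz, Sur quelques applications g\'eom\'etriques des s\'eries de Fourier, \emph{Ann. Sci. \'Ecole Norm. Sup. (3)} 19 (1902), 357--408.

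\bibitem{Reifenberg} E.~R. Reifenberg, An epiperimetric inequality related to the analyticity of minimal surfaces, \emph{Ann. of Math. (2)} 80 (1964), 1--14.

\bibitem{Riviere} T. Rivi\`ere, A lower-epiperimetric inequality for area-minimizing surfaces, \emph{Comm. Pure Appl. Math.} 57 (2004), 1673--1685.

\bibitem{Simon} L. Simon, \emph{Lectures on Geometric Measure Theory}, Proc. Centre Math. Anal. Austral. Nat. Univ. 3, Canberra, 1983.

\bibitem{White} B. White, Tangent cones to two-dimensional area-minimizing integral currents are unique, \emph{Duke Math. J.} 50 (1983), 143--160.

\end{thebibliography}
\end{document}
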